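\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=1.1in,top=1in,bottom=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Norm}[1]{\Bigl\lVert #1\Bigr\rVert}
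\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Bulk eigenvalue statistics for random Floquet circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be one period of a quantum circuit on $\ell$ sites of dimension $q$, made of independent Haar gates in an arbitrary fixed connected architecture. We show that, as $q\to\infty$, the gap distribution and the local correlation functions of its $N=q^\ell$ eigenvalues converge to those of the Circular Unitary Ensemble. For two-site gates, $U$ depends on only $O(N^{4/\ell})$ random parameters. The result follows from a general criterion, which deduces universality from invariance under a noise with as few as $N^\varepsilon$ directions and from mixing estimates for times up to a small power of $N$.
\end{abstract}

\section{Introduction and results}

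\subsection{Introduction}

Wigner proposed random matrices as a model for the energy levels of interacting many-body systems, and Bohigas, Giannoni and Schmit \cite{BGS} extended the prediction to quantized chaotic dynamics. The operators in these predictions are highly structured and contain little or no randomness. Rigorous work has approached them by removing randomness step by step from the Wigner ensemble, for which universality is well understood \cite{EY}.

Regular graphs have been a central example. Bauerschmidt, Huang, Knowles and Yau \cite{BHKY} obtained bulk universality for random regular graphs of polynomially growing degree. They showed that the switching dynamics, which preserves the ensemble, acts on spectral observables like Dyson Brownian motion. Bourgade and Huang \cite{BH} reached polylogarithmic degree, and fixed degree was recently settled by OpenAI \cite{OAI} and by He, Huang and Wang \cite{HHW}. Even a cubic graph, however, has more random edges than eigenvalues, and these proofs rely on resampling a typical edge.

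A many-body system with local interactions is in a different regime. Its number of parameters grows linearly with the number of sites, while its number of eigenvalues grows exponentially. Any dynamics on the parameters therefore moves the spectrum along a set of very small dimension. The standard minimal model of this kind is the random Floquet circuit of Chan, De Luca and Chalker \cite{CDC}. They computed its spectral form factor at fixed times in the limit of large local dimension, and found the random matrix answer. Level spacings are governed by times of the order of the dimension of the Hilbert space, where that expansion gives no information.

Here we determine the local eigenvalue statistics of this model, for any number of sites and any connected geometry. To our knowledge, this is the first proof of Wigner--Dyson statistics on the scale of the level spacing for a locally interacting system with arbitrarily many sites.

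\subsection{Main results}

An \emph{architecture} on the sites $\{1,\dots,\ell\}$ is a finite sequence $I_1,\dots,I_G$ of nonempty sets of sites. It is \emph{connected} if these sets cover all sites and form a connected hypergraph. Let $u_k$ be a Haar unitary on $(\C^q)^{\otimes I_k}$, extended by the identity on the other sites, with $u_1,\dots,u_G$ independent. The \emph{Floquet operator} is
\[
U=u_G\cdots u_1\in \mathrm U(N),\qquad N=q^\ell .
\]
The brickwork circuit of \cite{CDC} is given by $\{1,2\},\{3,4\},\dots,\{2,3\},\{4,5\},\dots$.

Write the eigenvalues of $U$ as $\ee^{2\pi\ii x_j/N}$ with $0\le x_1\le\dots\le x_N<N$, and extend them to $j\in\Z$ by $x_{j+N}=x_j+N$. In the following three statements a connected architecture is fixed and $q\to\infty$. We write $\E_{\rm CUE}$ for the expectation under the Haar measure on $\mathrm U(N)$.

\begin{theorem}\label{thm:gap}
The empirical gap distribution of $U$ converges to that of the CUE. That is, for $k\ge1$ and $\phi\in C_c(\R^k)$, the statistic
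\[
\Phi=\frac1N\sum_{j=1}^N\phi(x_{j+1}-x_j,\dots,x_{j+k}-x_j)
\]
satisfies $\Phi-\E_{\rm CUE}\Phi\to0$ in probability.
\end{theorem}

\begin{theorem}\label{thm:corr}
The point process $\sum_{j\in\Z}\delta_{x_j}$ converges in law to the sine process. Moreover, for $k\ge1$ and $\phi\in C_c(\R^k)$,
\[
\E\sum_{j_1,\dots,j_k\text{ distinct}}\phi(x_{j_1},\dots,x_{j_k})
\;\longrightarrow\;
\int_{\R^k}\phi(x)\det\Bigl(\frac{\sin\pi(x_a-x_b)}{\pi(x_a-x_b)}\Bigr)_{a,b=1}^k\dd x .
\]
\end{theorem}

In particular, the spectral form factor has the predicted ramp and plateau.

\begin{corollary}\label{cor:sff}
For $\phi\in C_c^\infty((0,\infty))$,
\[
\frac1{N^2}\sum_{t\ge1}\phi(t/N)\,\E|\tr U^t|^2\;\longrightarrow\;\int_0^\infty\phi(v)\,(v\wedge1)\,\dd v .
\]
\end{corollary}

Connectedness cannot be dropped: the tensor product of two independent CUE matrices has Poisson statistics \cite{TSKZZ}. The limit $q\to\infty$ is essential for our proof, and we do not treat fixed $q$ with $\ell\to\infty$.

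All three results are instances of a general criterion, Theorem~\ref{thm:general} below. As in \cite{BHKY}, we compare a dynamics that preserves the ensemble with Dyson Brownian motion. Ours is Brownian motion on the unitary group of a single site. It has $q^2=N^{2/\ell}$ directions, whereas Dyson Brownian motion has $N^2$, so the two are far apart on the whole Hilbert space. We prove that they nevertheless agree on a narrow spectral window, up to a translation of the window.

The main step is an induction on the width of the window. Shrinking the window by a factor $\delta$ magnifies the difference of the two covariances by a power of $1/\delta$, unless the new spectral subspace is in generic position with respect to this difference. There is far too little randomness to obtain genericity from a union bound over vectors. Instead, we measure all errors in a Schatten norm of large fixed exponent. In this norm, the induction hypothesis itself makes the fluctuation of each error small relative to that error (Lemma~\ref{lem:gain}). Thus no power of $N$ is lost between the first scale and the last.

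\subsection{Further related results}

Kos, Ljubotina and Prosen \cite{KLP} derived the first terms of the random matrix form factor for kicked spin systems within a random phase approximation. Bertini, Kos and Prosen \cite{BKP18,BKP21} computed the form factor of dual-unitary circuits exactly, at fixed time and in the limit of infinitely many sites.

We identify the limiting point process by the loop equation criterion of Bourgade and Huang \cite{BH}. Deriving these equations from an invariant dynamics is also the route taken for regular graphs in \cite{BH,HHW}. Our induction follows resolvents along characteristics, a method developed in \cite{HL,SW} and applied to unitary Brownian motion in \cite{AL}. The gain from centring an observable between two resolvents is familiar from the work on eigenstate thermalization \cite{CES,CEH}. Our hypotheses are related to quantum expanders \cite{Has} and to the matrix alignment parameters of \cite{Tro,BBvH}. The short-time estimates use the Weingarten calculus \cite{CS,CM} and its interpretation through surfaces \cite{MP}.

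\paragraph{Notation.}
The operator norm is $\norm\cdot$, the unnormalized Schatten norms are $\norm\cdot_r$, and $\tau=N^{-1}\tr$. Matrix units are denoted by $e_{\alpha\beta}$. The matrix algebra $M_N$ carries the Hilbert--Schmidt inner product, and norms of maps on $M_N$ refer to it unless we say otherwise. We identify $M_N$ with $\C^N\otimes\C^N$, so that $Y\mapsto XYX'$ becomes $X\otimes X'^{\mathsf T}$. The partial traces are $\tr_1$ and $\tr_2$.

We write $X\prec Y$, or $X=O_\prec(Y)$, if $\mathbb P(|X|>N^\varepsilon Y)\le N^{-D}$ for all fixed $\varepsilon,D>0$ and large $N$, uniformly in all parameters. For matrices, $O_\prec$ refers to the operator norm. All functions of $U$ and of the spectral parameters that appear below are bounded by $N^C$ and are $N^C$-Lipschitz (near $y=\infty$ we use the parameter $\ee^{-y}$). Hence such bounds hold simultaneously for all spectral parameters, and exceptional events do not affect expectations.

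\section{Strategy of proof}

\subsection{Invariant dynamics and short-time mixing}

Let $B_1,\dots,B_M$, with $M\le N^2$, be deterministic Hermitian $N\times N$ matrices such that $\sum_\alpha B_\alpha^2=1$. Define two self-adjoint maps on $M_N$ by
\[
S[Y]=\sum_\alpha B_\alpha YB_\alpha,\qquad Q[Y]=\tau(Y)\,1 .
\]

\begin{definition}\label{def:mixing}
A random unitary $U$ is \emph{invariant} if its law is preserved by $U\mapsto\ee^{\ii t}U$ and $U\mapsto\ee^{\ii tB_\alpha}U$ for all $t\in\R$ and all $\alpha$. It is \emph{mixing} if there are constants $\mathfrak a\in(0,1/2]$ and $t_0$ such that, with $L=N^{\mathfrak a}$,
\begin{align}
\norm{(\tau(B_\alpha B_\beta))_{\alpha\beta}}+\Norm{\sum_\alpha B_\alpha\otimes B_\alpha}&\le L^{-10},\label{mix1}\\
\norm{S[U^t]}&\prec L^{-10}&&(1\le t\le L),\label{mix2}\\
\Norm{\sum_{\alpha,\beta}B_\beta U^tB_\alpha\otimes e_{\alpha\beta}}&\prec L^{-10}&&(0\le t\le L),\label{mix3}\\
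\norm{\,|S-Q|^{1/2}(U^s\otimes\bar U^t)|S-Q|^{1/2}}&\prec L^{-10}&&(t_0\le|s|\vee|t|\le L).\label{mix4}
\end{align}
\end{definition}

\begin{theorem}\label{thm:general}
The conclusions of Theorems~\ref{thm:gap}--\ref{thm:corr} and Corollary~\ref{cor:sff} hold for every sequence of invariant and mixing random unitaries with $N\to\infty$.
\end{theorem}

The exponent $\mathfrak a$ may be arbitrarily small. The hypotheses thus concern times up to $N^{\mathfrak a}$, while the conclusions concern times of order $N$.

\subsection{The dynamics in a spectral window}

For $\re y\ne0$ set
\[
F_y=\frac{1+\ee^{-y}U}{1-\ee^{-y}U},\qquad m_y=\tau(F_y),\qquad F_{\pm\infty}=\pm1 .
\]
Until Section~\ref{sec:loop}, $y$ is real. Then $F_{-y}=-F_y^*$, and $P_y=\re F_y$ is positive for $y>0$. We have
\begin{equation}\label{res}
\partial_yF_y=-\tfrac12(F_y^2-1),\qquad
(F_{y'}+1)(F_y-1)=\frac{2(F_y-F_{y'})}{1-\ee^{y-y'}} .
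\end{equation}
The window of width $\eta\le1/2$ around the point $1$ is described by
\[
W=\int_\eta^1P_y\,\frac{\dd y}y,\qquad w=\eta W,\qquad n=N\eta,\qquad f_y=W^{-1/2}F_yW^{-1/2}.
\]
At an eigenvalue $\ee^{\ii\theta}$ with $|\theta|\le\pi$, the function $W$ is comparable to $(\eta+|\theta|)^{-1}$. Consequently
\begin{equation}\label{Wbounds}
\norm w+\norm{W^{-1}}+\sup_{|y|\ge\eta}\norm{f_y}\le C,\qquad 0\le\re f_\eta\le Cw,\qquad \int_\eta^1\re f_y\,\frac{\dd y}y=1 .
\end{equation}
We centre the noise in the window and rescale it:
\begin{equation}\label{Kdef}
b_\alpha=\frac{\tau(P_\eta B_\alpha)}{\tau(P_\eta)},\qquad B_\alpha^\circ=B_\alpha-b_\alpha,\qquad
K_\alpha=\sqrt\eta\,W^{1/2}B_\alpha^\circ W^{1/2}.
\end{equation}
Note that $\sum_\alpha b_\alpha^2\le1$. Set $S^\circ[Y]=\sum_\alpha B^\circ_\alpha YB^\circ_\alpha$ and
\begin{gather*}
\cS[Y]=\sum_\alpha K_\alpha YK_\alpha,\qquad \cP[Y]=\frac{\tr(wY)}n\,w,\qquad \cE=\cS-\cP,\\
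\cC[Y]=\sum_\alpha K_\alpha\tr(K_\alpha Y),\qquad
\Theta[Y]=\sum_{\alpha,\beta}K_\beta YK_\alpha\otimes e_{\alpha\beta}.
\end{gather*}

Dyson Brownian motion on $\mathrm U(N)$ corresponds to the family $(\hat B_\alpha)$ obtained by multiplying an orthonormal basis of the Hermitian matrices by $N^{-1/2}$. It satisfies $\sum\hat B_\alpha Y\hat B_\alpha=\tau(Y)$ and $\sum\hat B_\alpha\tr(\hat B_\alpha Y)=Y/N$. A hat indicates an object built from this family and the same matrix $U$. The difference between the two dynamics in the window is the tensor
\[
\cD=\sum_\alpha K_\alpha\otimes K_\alpha-\sum_\alpha\hat K_\alpha\otimes\hat K_\alpha\;\in\;M_N\otimes M_N .
\]
Its four indices can be split into two pairs in three ways. This gives three Hermitian $N^2\times N^2$ matrices,
\[
\cD_1=\cC-\hat\cC,\qquad \cD_2=\cS-\hat\cS,\qquad \cD_3=\cD\ \text{ acting on }\C^N\otimes\C^N,
\]
with a common Hilbert--Schmidt norm $\norm\cD_2$.

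\subsection{Outline of proof of Theorems~\ref{thm:gap}--\ref{thm:corr}}

Given $L=N^{\mathfrak a}$, we put $\kappa=L^{-1/2}$ and $\omega=\kappa^{1/10}$. The induction runs from $\eta=\kappa$ to $\eta=(\omega N)^{-1}$. We fix a constant $p\ge4$ so large that the first condition below holds, and then a constant integer $J$ so large that the second holds:
\begin{equation}\label{par}
Z:=N^{10/p}\le\omega^{-1/4},\qquad
\delta:=(\kappa\omega N)^{-1/J}\ge\varrho^{1/100},\qquad\text{where }\varrho:=\omega^{2/p}.
\end{equation}
We shall often use the consequences $\varrho\delta^{-100}\le1$ and $\delta^{-100}N^{3/p}\le Z$. Define
\[
\psi_0=n\kappa+Z\kappa^{1/2},\qquad\psi_1=Z^2n\kappa^2+\kappa^{1/2},\qquad\psi_2=\kappa^{1/2}.
\]

\begin{definition}\label{def:reg}
Let $(\omega N)^{-1}\le\eta\le\kappa$. We call $U$ \emph{regular at scale $\eta$} if, uniformly in $y\in[\eta,\infty]$,
\begin{equation}\label{R1}
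\norm{\Theta[f_y]}_p\prec Z\omega,\qquad\norm{\cE[f_y]}_p\prec\delta^{-10}Z\omega,\qquad n^{1/p}|m_y-1|\prec\delta^{-20}Z\omega,
\end{equation}
and if
\begin{equation}\label{R2}
\norm\cD_2\prec\psi_0,\qquad\norm{\cD_1}_p\prec\psi_1,\qquad\norm{\cD_2}_p+\norm{\cD_3}_p\prec\psi_2 .
\end{equation}
\end{definition}

The right-hand sides of \eqref{R1} are at most $\omega^{1/2}$. The proof consists of the following four propositions, of which the third is the main one.

\begin{proposition}\label{prop:circuit}
Let $U$ be the Floquet operator of a connected architecture. Let $(q^{1/2}B_\alpha)$ be an orthonormal basis of the Hermitian $q\times q$ matrices, acting on site $1$. Then $U$ is invariant and mixing.
\end{proposition}

\begin{proposition}\label{prop:init}
If $U$ is mixing, then it is regular at scale $\kappa$.
\end{proposition}

\begin{proposition}\label{prop:step}
If $U$ is invariant and regular at scale $\eta$, and $\delta\eta\ge(\omega N)^{-1}$, then $U$ is regular at scale $\delta\eta$.
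\end{proposition}

For the last proposition, define
\[
\mathsf s(\zeta)=\ii\,m_{-2\ii\zeta/N}=-\frac1N\sum_{j=1}^N\cot\frac{\zeta+\pi x_j}N .
\]
This is a Nevanlinna function whose representing measure is $\sum_{j\in\Z}\delta_{-\pi x_j}$.

\begin{proposition}\label{prop:loop}
Let $U$ be invariant and regular at scale $(\omega N)^{-1}$. Then for each $k\ge1$, uniformly for $\zeta_1,\dots,\zeta_k$ in a compact subset of $\C\setminus\R$,
\begin{equation}\label{loop}
\E\biggl[(\mathsf s(\zeta_1)^2+1)\prod_{j=2}^k\mathsf s(\zeta_j)
+\sum_{j=2}^k\partial_{\zeta_j}\frac{\mathsf s(\zeta_1)-\mathsf s(\zeta_j)}{\zeta_1-\zeta_j}\prod_{l\ne1,j}\mathsf s(\zeta_l)\biggr]
=o\bigl(1+\E|\mathsf s(\zeta_1)|^{k+1}\bigr).
\end{equation}
\end{proposition}

We combine these with the following special case ($\beta=2$) of \cite[Theorem~1.9]{BH}.

\begin{theorem}[Bourgade--Huang]\label{thm:BH}
Let $\mathsf s=\mathsf s_N$ be random Nevanlinna functions, extended by $\mathsf s(\bar\zeta)=\overline{\mathsf s(\zeta)}$, whose representing measures are locally finite sums of unit point masses. Suppose that each $\mathsf s(\zeta)$ has moments of all orders, and that \eqref{loop} holds for every $k$, uniformly on compact sets. Then the representing measures converge in law, in the vague topology, to the sine process of intensity $1/\pi$.
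\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Proposition~\ref{prop:init} and $J$ applications of Proposition~\ref{prop:step} give regularity at scale $(\omega N)^{-1}$. Proposition~\ref{prop:loop} and Theorem~\ref{thm:BH} then give convergence in law to the sine process, which is symmetric under reflection.

Next take $\zeta_1=\ii$ in \eqref{loop}, and choose the other $\zeta_j=\pm\ii$ so that the first product is $\mathsf s(\ii)^{r-2}\,\overline{\mathsf s(\ii)}{}^{\,r}$, where $r\ge2$. By the integral representation, the differentiated quotients are $O(\im\mathsf s(\ii))$. Hence
\[
\E|\mathsf s(\ii)|^{2r}\le C_r\,\E(1+|\mathsf s(\ii)|)^{2r-2}+o(1)\,\E|\mathsf s(\ii)|^{2r}.
\]
So all moments of $\mathsf s(\ii)$ are bounded, and so are those of the number of $x_j$ in a bounded interval. This yields the convergence of the correlation functions.

For the form factor, set $\hat\phi(x)=\int\phi(v)\ee^{2\pi\ii vx}\dd v$. By Poisson summation and invariance under phases, the left-hand side in Corollary~\ref{cor:sff} equals $\E\sum_{i,j\in\Z}\chi(x_i)\hat\phi(x_i-x_j)$, for any $\chi\in C_c(\R)$ of integral one. The second moment bound and stationarity control the terms with $|x_i-x_j|$ large. The limit is therefore
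\[
\hat\phi(0)+\int\hat\phi(x)\Bigl(1-\frac{\sin^2\pi x}{\pi^2x^2}\Bigr)\dd x=\int_0^\infty\phi(v)(v\wedge1)\,\dd v .
\]

For the gaps, let $\nu_U$ be the law, given $U$, of the configuration $(x_j)$ shifted by a uniform element of $[0,N]$. It is translation invariant, and $\E\nu_U$ converges to the law of the sine process. That law is ergodic \cite{Sos}, hence extremal among translation invariant laws. It follows that $\nu_U$ converges to it in probability. Finally, $\Phi$ is the $\nu_U$-expectation of $\sum_j\chi(x_j)\phi(x_{j+1}-x_j,\dots,x_{j+k}-x_j)$. This is a continuous function of the configuration with bounded second moment. Thus $\Phi$ converges in probability to its value for the sine process, which is also the limit of $\E_{\rm CUE}\Phi$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:gap}--\ref{thm:corr} and Corollary~\ref{cor:sff}]
Combine Theorem~\ref{thm:general} with Proposition~\ref{prop:circuit}.
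\end{proof}

\section{Short-time mixing of circuits}

In this section we prove Proposition~\ref{prop:circuit}. Constants may depend on the architecture. Let $Q_i$ be the orthogonal projection of $M_N$ onto the matrices that act trivially on site $i$. On the two copies of site $i$ in $\C^N\otimes\C^N$ it is $q^{-1}\Omega\Omega^*$, where $\Omega=\sum_ae_a\otimes e_a$. Thus $S=Q_1$ and $Q=Q_1\cdots Q_\ell$.

\begin{lemma}\label{lem:words}
There are $c,C>0$ such that the following bounds hold for $|s|,|t|\le L\le q^c$.
\begin{enumerate}
\item[(i)] The partial transpose $T$ of $U^t$ on site $1$ satisfies $\norm T\prec L^C$.
\item[(ii)] If $s\ne t$, then $T=Q_1(U^s\otimes\bar U^t)Q_1$ satisfies $\norm T\prec L^C/q$.
\item[(iii)] Let $t\ge1$, and write $(U\otimes\bar U)^t$ as a product of the gates $u_k\otimes\bar u_k$. Let $T$ be obtained by inserting at most $3\ell+2$ projections from $\{Q_1,\dots,Q_\ell\}$ and one factor $1-Q_j$. Suppose that the last factor acting on site $j$ before $1-Q_j$ is a gate, and that for some site $i$ of this gate, the gate lies between two copies of $Q_i$. Then $\norm T\prec L^C/q$.
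\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:circuit}]
A unitary on site $1$ multiplying $U$ from the left is absorbed by the last gate acting on that site. This proves invariance.

Take $L$ to be a sufficiently small power of $q$. We have $\tau(B_\alpha B_\beta)=q^{-2}\delta_{\alpha\beta}$, and $q\sum B_\alpha\otimes B_\alpha$ is the flip of the two copies of site $1$. This gives \eqref{mix1}. Lemma~\ref{lem:words}(ii) gives \eqref{mix2}, since $\norm{S[U^t]}=\norm{Q_1(U^t\otimes1)Q_1}$. In \eqref{mix3}, unitary changes of the indices $\alpha$ and $\beta$ allow us to replace the $B_\alpha$ by $q^{-1/2}e_{ab}$. If $U^t=\sum e_{bc}\otimes Y_{bc}$, the operator becomes $q^{-1}\sum e_{ad}\otimes Y_{bc}\otimes e_{(c,d),(a,b)}$. Its norm is $q^{-1}\norm{\sum e_{cb}\otimes Y_{bc}}$, so Lemma~\ref{lem:words}(i) applies.

We have $|S-Q|^{1/2}=Q_1-Q$, so \eqref{mix4} for $s\ne t$ follows from Lemma~\ref{lem:words}(ii). Taking adjoints if necessary, it remains to treat $s=t\ge t_0:=2\ell+2$. Put $\mathcal U=U\otimes\bar U$ and $r=\lfloor t/2\rfloor$. Since $Q$ commutes with $\mathcal U$ and $Q_1$,
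\[
(Q_1-Q)\,\mathcal U^t(Q_1-Q)=\sum_{j=1}^\ell Q_1\,\mathcal U^{t-r}\,Q_1\cdots Q_{j-1}(1-Q_j)\,\mathcal U^rQ_1 .
\]
Fix $j$, and choose distinct sites $1=i_0,i_1,\dots,i_k=j$ such that $i_{\nu-1}$ and $i_\nu$ share a gate. For $\nu=1,\dots,k$ in turn, insert $Q_{i_\nu}$ directly after this gate in the periods numbered $\nu$ and $t+1-\nu$. Both gates lie between two copies of $Q_{i_{\nu-1}}$. After expanding the central factor $1-Q_j$, we see that each insertion changes the operator by two terms of type (iii). The operator obtained at the end is itself of type (iii), with $i=j$. Hence the sum is $O_\prec(L^C/q)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:words}]
We bound $\E\tr(TT^*)^K$ for fixed $K$. The constants $C$ below do not depend on $K$. The trace contains at most $\Lambda=CKL$ gate entries. Its expectation vanishes unless $u_k$ and $\bar u_k$ occur equally often, say $a_k$ times each.

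The Weingarten formula \cite{CS} expresses the expectation as a sum over pairs of bijections $\pi_k,\pi_k'$ from the occurrences of $u_k$ to those of $\bar u_k$. The bijection $\pi_k$ identifies row indices, $\pi'_k$ identifies column indices, and the weight is $\prod_k\mathrm{Wg}(\pi_k^{-1}\pi_k',q^{|I_k|})$. Let $h_k$ be the least number of transpositions with product $\pi_k^{-1}\pi'_k$. By \cite[Theorem~3.2]{CM},
\[
|\mathrm{Wg}(\pi_k^{-1}\pi'_k,d)|\le2\cdot4^{h_k}d^{-a_k-h_k}\qquad\text{if }d\ge4a_k^{7/4}.
\]

In case (iii), call the gate in the statement \emph{marked}. If $\pi$ pairs a marked $u_k$ with the $\bar u_k$ in the same factor, then $1-Q_j$ is applied to $\Omega$, and the term vanishes. We discard all these terms, and only then expand the $2K$ factors $1-Q_j$.

Fix a site $i$. Before the pairings are applied, its indices run along $d_i\le CK$ closed cycles. Each cycle spells a cyclic word, possibly empty, in the letters $u_k^{\pm1}$ with $i\in I_k$. Here a wire in the second tensor factor, or a transposed wire, is read backwards. The words have at most $CK$ sign changes in total. If the trace contains $r_i\ge1$ factors $Q_i$, then $d_i=r_i$; otherwise $d_i\le2$. Let $l_i$ be the number of free indices at site $i$ after the pairings are applied, and set
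\[
a^{(i)}=\sum_{k:\,i\in I_k}a_k,\qquad h^{(i)}=\sum_{k:\,i\in I_k}h_k,\qquad g_i=d_i+a^{(i)}+h^{(i)}-l_i .
\]
Each $Q_i$ carries a factor $q^{-1}$. Hence a term is bounded by $C\,4^{\sum h_k}q^{2\ell-g}$, where $g=\sum_ig_i$.

\emph{Lower bound on $g$.} Call a cycle \emph{planar} if $\pi$ pairs its letters among themselves without crossings. We claim that $g_i$ is at least the number of nonplanar cycles at site $i$. Multiplying $\pi'$ by a transposition changes $l_i$ by at most one, so it suffices to treat $\pi'=\pi$. In that case the cycles, pairs and free indices are the vertices, edges and faces of an oriented ribbon graph. By Euler's formula, a component with $d$ vertices and genus $\mathsf g$ contributes $2d-2+2\mathsf g$ to $g_i$. This is at least $d$, unless $d=1$ and $\mathsf g=0$. The claim follows.

In case (ii), each of the $2K$ factors $T,T^*$ contains a cycle at site $1$ with unequal numbers of positive and negative letters. Such a cycle is nonplanar. In case (iii), the cycle at site $i$ through a marked gate spells $vv^{-1}$ for a word $v$ in positive letters. Its only noncrossing pairing of positive with negative letters matches each letter with its mirror image, and we have discarded these terms. Hence $g\ge g_*$, where $g_*=2K$ in cases (ii) and (iii), and $g_*=0$ in case (i).

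\emph{Number of terms.} At site $i$ there are $2a^{(i)}$ arcs between consecutive letters. Apart from the empty cycles, each free index is a closed chain of arcs. A chain with a single arc can occur only at a sign change. If $b$ arcs lie on chains of length at least three, then $l_i\le CK+a^{(i)}-b/6$. Therefore
\[
b/6+h^{(i)}\le CK+g_i .
\]
Let $x,x'$ be consecutive positive letters. If the arc between them lies on a chain of length two, then $\pi'(x)$ determines $\pi(x')$. Moreover, $\pi'(x)=\pi(x)$ for all but $2h^{(i)}$ letters. So the pairings of the gates at site $i$ are determined by one value in each maximal run of positive letters, together with the positions and values of $O(K+g_i)$ exceptions. It follows that there are at most $\Lambda^{C(K+g)}$ terms with a given $g$. The factor $4^{\sum h_k}$ obeys the same bound.

For $c$ small enough we conclude that
\[
\E\tr(TT^*)^K\le C_Kq^{2\ell}\sum_{g\ge g_*}\Lambda^{C(K+g)}q^{-g}\le C_K\,q^{2\ell-g_*}L^{CK}.
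\]
Since $K$ is arbitrary, Markov's inequality completes the proof.
\end{proof}

\section{Stability under change of scale}

This section proves Propositions~\ref{prop:init}--\ref{prop:step}. The circuit plays no further role.

\subsection{Centring and the initial scale}\label{sec:centre}

Let $K_\alpha^0=\sqrt\eta\,W^{1/2}B_\alpha W^{1/2}$, and use the superscript $0$ for the objects built from this uncentred family. Then
\[
K_\alpha=K^0_\alpha-\lambda(K_\alpha^0)\,w,\qquad\lambda(Y)=\frac{\tr(Y\re f_\eta)}{n\re m_\eta}.
\]
Suppose that $|m_y-1|\prec\omega^{1/2}$ for $y\ge\eta$. Then $\tr w\prec n$, and \eqref{Wbounds} gives $|\lambda(Y)|\prec\norm Y_2/\sqrt n$. Hence the map $Y\mapsto Y-\lambda(Y)w$ has norm $O_\prec(1)$, and $\sum_\alpha\lambda(K_\alpha^0)^2\prec\norm{\cC^0}/n$.

The effect of a centring is controlled by the following observation.

\begin{lemma}\label{lem:centre}
Let $(K_\alpha)$ be any Hermitian family with $\norm{\sum K_\alpha^2}\prec1$, and let $c$ be a real vector with $|c|\prec1$. Replacing $K_\alpha$ by $K_\alpha-c_\alpha w$ changes $\cS$ and $\sum K_\alpha\otimes K_\alpha$ by $O_\prec(|c|)$. It changes $\cS[Y]$ and $\Theta[Y]$ by $O_\prec(|c|\,\norm Y)$.
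\end{lemma}

\begin{proof}
Expand the products. The row and the column with entries $K_\alpha$ have norm $\norm{\sum K_\alpha^2}^{1/2}$, and $\norm{\sum c_\alpha K_\alpha}\le|c|\,\norm{\sum K_\alpha^2}^{1/2}$.
\end{proof}

For the reference family, $\hat\cS^0=\cP$ and $\hat\cC^0[Y]=wYw/n$, while $\sum\hat K^0_\alpha\otimes\hat K^0_\alpha$ is $(w\otimes w)/n$ times the flip. The centring vector therefore has length $O_\prec(1/n)$, and
\begin{equation}\label{ref}
\norm{\hat\cS-\cP}+\norm{\hat\cC}+\Norm{\sum\hat K_\alpha\otimes\hat K_\alpha}\prec\frac1n,\qquad
\norm{\hat\cC}_2+\norm{\hat\cS[1]}\prec1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:init}]
Here $\eta=\kappa=L^{-1/2}$ and $n\ge L$. For $y\ge\eta$, the series $F_y=1+2\sum_{t\ge1}\ee^{-yt}U^t$ may be cut at $t=L$ with a superpolynomially small error. By \eqref{mix2}, \eqref{mix3} and $\tau(U^t)=\tau(S[U^t])$,
\[
|m_y-1|+\norm{\cS^0[f_y]-w}+\norm{\Theta^0[f_y]}\prec L^{-9}.
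\]
In particular $\norm{\cS^0[1]}\prec1$, by \eqref{Wbounds}. From \eqref{mix1} and $\norm W\le C/\eta$ we get
\[
\norm{\cC^0}\le CnL^{-9},\qquad\tr\cC^0\le CnL,\qquad\norm{\cC^0}_2\le CnL^{-4},\qquad\Norm{\sum K_\alpha^0\otimes K_\alpha^0}\le CL^{-9}.
\]
The coefficient of $U^t$ in the Fourier series of $W$ is at most $\ee^{-\eta|t|}\log N$. Hence \eqref{mix4} gives
\[
\norm{\cS^0-\cP}\le\eta\,\norm{\,|S-Q|^{1/2}(W\otimes\bar W)|S-Q|^{1/2}}\prec\eta\,(1+L^{-8})\le2\kappa .
\]
The centring vector has length $O_\prec(L^{-4})$. We apply Lemma~\ref{lem:centre} and \eqref{ref}, and pass from operator norms to $\norm\cdot_p$ at the cost of a factor $N^{3/p}\le Z$. This gives \eqref{R1}--\eqref{R2}.
\end{proof}

\subsection{Consequences of regularity}

For the rest of this section, $U$ satisfies the hypotheses of Proposition~\ref{prop:step}. Set
\[
\sigma=(\psi_1/n)^{1/2}+1/n,\qquad\mu=\sigma\wedge(\psi_0/\sqrt n).
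\]
Since $n\ge1/\omega$, we have $\sigma\le C\omega$. From \eqref{Wbounds}, \eqref{R1}, \eqref{R2} and \eqref{ref} we obtain
\begin{gather}
\tr w\prec n,\qquad\cS[1]=\frac{\tr w}n\,w+O_\prec(\omega^{1/2}),\label{basic1}\\
\norm\cE+\Norm{\sum K_\alpha\otimes K_\alpha}\prec\omega,\qquad\norm\cC\prec n\sigma^2,\qquad\norm\cC_2\prec\psi_0+1.\label{basic2}
\end{gather}
For unit vectors $u,v$ we have $\sum_\alpha|v^*K_\alpha u|^2=\langle vv^*,\cS[uu^*]\rangle\le\norm\cE+C/n$. By the singular value decomposition, simultaneously for all $Y$,
\begin{equation}\label{weak}
\sum_\alpha|\tr K_\alpha Y|^2\prec\omega\norm Y_1^2 .
\end{equation}
We also have
\begin{equation}\label{thin}
\norm{\tr_i\cD_j^2}\prec n\mu^2\qquad(i=1,2;\ j=1,2,3).
\end{equation}
Indeed, the left-hand side is at most $\norm\cD_2^2$. For the bound by $n\sigma^2$, the inequality $(X-X')^2\le2X^2+2X'^2$ lets us treat the two families separately. For $j=1$ we use $\cC^2\le\norm\cC\,\cC$. For $j=2,3$, the partial trace is $\sum\tr(K_\alpha K_\beta)K_\alpha K_\beta$ or its transpose. In each case we obtain the bound $\norm\cC\,\norm{\cS[1]}$.

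The next lemma is the source of the gain in the induction.

\begin{lemma}\label{lem:gain}
Let $r\ge2$ and $d\le N^2$. Simultaneously for all matrices $X$ on $\C^N\otimes\C^d$,
\begin{equation}\label{gain0}
\norm{(\cE\otimes\id)X}_r\prec\omega^{2/r}\norm X_r .
\end{equation}
If $X\ge0$ and $Y$ acts on the first factor, then
\begin{equation}\label{gain}
\norm{(\cS\otimes\id)[Y^*XY]}_r\prec\norm Y^2\Bigl(\omega^{2/r}\norm X_r+N^{3/r}\min\Bigl\{\frac{\norm{\tr_1X}}n,\ \frac{\norm{\tr_1X^2}^{1/2}}{\sqrt n}\Bigr\}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
For $r=2$, the map $\cE\otimes\id$ has norm $\norm\cE\prec\omega$. For $r=\infty$, its norm is at most $\norm{\cS[1]}+\norm{\cP[1]}\prec1$, because $\cS$ and $\cP$ are completely positive. Riesz--Thorin interpolation gives \eqref{gain0}.

It remains to bound $(\cP\otimes\id)[Y^*XY]=w\otimes\tr_1(YwY^*X)/n$. Its operator norm is at most $C\norm Y^2\norm{\tr_1X}/n$. For the second bound, use $X\le v+X^2/v$ and $\tr w\prec n$, and optimize over $v>0$.
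\end{proof}

We estimate martingales by the following standard fact. Let $\xi_\alpha$ be independent standard Brownian motions, let $Y_\alpha(s)$ be adapted matrices of size at most $N^C$, and let $r\ge2$ be fixed. Then, for deterministic $x$,
\begin{equation}\label{BDG}
\sup_{s\le2}\Bigl(\Norm{\sum Y_\alpha^*Y_\alpha}_{r/2}+\Norm{\sum Y_\alpha Y_\alpha^*}_{r/2}\Bigr)\prec x^2
\quad\Longrightarrow\quad
\sup_{s\le2}\Norm{\sum_\alpha\int_0^sY_\alpha\,\dd\xi_\alpha}_r\prec x .
\end{equation}
After stopping, this follows from the Burkholder inequality in the $2$-smooth Schatten class \cite{NVW} and the noncommutative Khintchine inequality \cite{LP}. Taking $r$ large shows that it also holds for $r=\infty$. We call the two sums on the left the column and row square functions.

\subsection{The flow}

Let the $\xi_\alpha$ be independent of $U$, and define $U_s=V_sU$ for $s\in[0,2]$ by
\begin{equation}\label{flow}
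\dd V=\ii\sqrt\eta\sum_\alpha B_\alpha^\circ V\dd\xi_\alpha-\frac\eta2S^\circ[1]V\dd s,\qquad V_0=1 .
\end{equation}
The objects $b,W,w,K_\alpha,\cS,\cD$, and so on, are those of the initial matrix $U$ and do not evolve. For $|y|\ge\delta\eta$ set
\[
y(s)=y+\operatorname{sgn}(y)\,\eta\,(1-s/2).
\]
Let $F$ denote $F_{y(s)}$ computed from $U_s$, and put
\[
f=f(s,y)=W^{-1/2}FW^{-1/2},\qquad f_\pm=f\pm W^{-1},\qquad m=\tau(F)=\tr(wf)/n .
\]
Since $|y(0)|\ge\eta$, regularity controls $f(0,y)$. It\^o's formula gives
\begin{equation}\label{ito}
\dd f=\frac\ii2\sum_\alpha f_+K_\alpha f_-\,\dd\xi_\alpha-\frac14f_+\Delta f_-\,\dd s,\qquad
\Delta=\cE[f]+(m-\operatorname{sgn}y)\,w .
\end{equation}
To check this for $y>0$, put $R=(1-\ee^{-y(s)}U_s)^{-1}=(F+1)/2$. The drift of $R$ is
\[
\tfrac\eta2R(1-S^\circ[1])(R-1)-\eta RS^\circ[R-1](R-1)=-\tfrac\eta2R(S^\circ[F]-1)(R-1),
\]
and $w^{1/2}(S^\circ[F]-1)w^{1/2}=\cS[f]-w=\Delta$. The case $y<0$ follows from $f(s,-y)=-f(s,y)^*$.

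\begin{lemma}\label{lem:apriori}
We have $\sup_{s,y}\norm{f(s,y)}\prec\delta^{-1}$.
\end{lemma}

\begin{proof}
Since $\norm{S^\circ[1]}\le4$, two applications of \eqref{BDG} give $V_s=1+\ii\sqrt\eta\sum\xi_\alpha(s)B_\alpha^\circ+O_\prec(\eta)$. For $y>0$ let $r_s=f_+/2=W^{-1/2}RW^{-1/2}$. Then $r_s^{-1}=r_0^{-1}-E$, where
\[
E=W^{1/2}\bigl(\ee^{-y(s)}V_s-\ee^{-y(0)}\bigr)W^{1/2}U=\Bigl(\ii\ee^{-y(s)}\sum_\alpha\xi_\alpha(s)K_\alpha+w^{1/2}O_\prec(1)w^{1/2}\Bigr)U .
\]
Fix $\varepsilon>0$ and let $\Pi$ be the spectral projection $\mathbf 1(w\le N^{-\varepsilon})$. It commutes with $U$ and $r_0$. By \eqref{BDG} and \eqref{basic1},
\[
\norm E\prec1,\qquad\norm{\Pi E\Pi}\prec\norm{\Pi\cS[1]\Pi}^{1/2}+N^{-\varepsilon}\prec N^{-\varepsilon/2}+\omega^{1/4}.
\]
Now use $r_s=r_0+r_0Er_s=r_0+r_sEr_0$ and $\norm{r_0}\le C$. The terms containing $\Pi E\Pi$ can be absorbed, so that
\[
\norm{\Pi r_s}\prec1+\norm{\Pi^\perp r_s},\qquad\norm{\Pi^\perp r_s\Pi}\prec1+\norm{\Pi^\perp r_s\Pi^\perp}.
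\]
Finally, $\norm{\Pi^\perp r_s\Pi^\perp}\le N^\varepsilon\eta\norm R\le CN^\varepsilon/\delta$, and $\varepsilon$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:one}
The bounds \eqref{R1} hold for $f(s,y)$ and $m$, simultaneously for $s\in[0,2]$ and $y\in[\delta\eta,\infty]$. In particular, $\sup_{s,y}\norm\Delta\prec\omega^{1/2}$.
\end{lemma}

\begin{proof}
Put $\vartheta=Z\omega$. Stop the flow when, for some $y$, one of the three quantities reaches $\delta^{-1}$ times its bound in \eqref{R1}. Up to this time $\norm\Delta_p\prec\delta^{-21}\vartheta\le\omega^{1/2}$. Also $\norm{\Theta[f_\pm]}_p\le2\delta^{-1}\vartheta$, since $f(s,\infty)=W^{-1}$. We show that the increments of the stopped processes satisfy \eqref{R1}. By continuity, the flow is then not stopped, outside an event of probability $O(N^{-D})$ for every $D$.

\emph{The process $\Theta[f]$.} Let $H=\sum_\beta K_\beta\otimes e_\beta$ be the column with entries $K_\beta$. Then
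\begin{equation}\label{TT}
\Theta[Y]^*=\Theta[Y^*],\qquad\Theta[Y]^*\Theta[Y]=(\cS\otimes\id)[Y^*HH^*Y],\qquad\norm{\tr_1HH^*}=\norm\cC\prec n\omega^2 .
\end{equation}
Using the middle identity twice, we find for the column square function
\[
\sum_\gamma\Theta[f_+K_\gamma f_-]^*\,\Theta[f_+K_\gamma f_-]=(\cS\otimes\id)[f_-^*Xf_-],\qquad X=\Theta[f_+]^*\Theta[f_+].
\]
By \eqref{TT}, $\norm{\tr_1X}\le\norm{\cS[1]}\norm{f_+}^2\norm\cC\prec\delta^{-2}n\omega^2$. The row square function has the same form. Hence \eqref{gain} with $r=p/2$ and \eqref{BDG} bound the martingale part by $O_\prec(\varrho\delta^{-2}\vartheta+N^{3/p}\delta^{-2}\omega)$.

For the drift, note that $\norm{Y^*HH^*Y}_{p/2}=\norm{\cS[YY^*]}_{p/2}\le\norm{\cS[1]}\norm Y_p^2$. Thus \eqref{TT} and \eqref{gain} give
\[
\norm{\Theta[Y]}_p\prec\varrho\norm Y_p+N^{3/p}\omega\norm Y .
\]
For $Y=f_+\Delta f_-$ this is $O_\prec(\varrho\delta^{-23}\vartheta+N^{3/p}\delta^{-2}\omega)$. By \eqref{par}, both parts are $O_\prec(\vartheta)$.

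\emph{The process $m$.} Its quadratic variation has density at most
\begin{equation}\label{mQV}
n^{-2}\sum_\alpha|\tr(K_\alpha f_-wf_+)|^2\le n^{-2}\norm\cC\,\norm{f_-wf_+}_2^2\prec\delta^{-4}\omega^2 .
\end{equation}
By \eqref{res}, its drift is $-\tr(wf_+\cE[f]f_-)/4n+\frac\eta2(m-1)\partial_ym$. H\"older's inequality and $\tr w\prec n$ bound the first term by $O_\prec(n^{-1/p}\delta^{-13}\vartheta)$.

For the second term, $|\partial_y^2F|=\frac12|F(F^2-1)|\le C(\delta\eta)^{-2}\re F$, so $|\partial^2_ym|\le C(\delta\eta)^{-2}$. Moreover $|m-1|\le\omega^{1/2}$ for all $y\ge\delta\eta$. Taylor's formula with step $\delta\eta\omega^{1/4}$ gives $\eta|\partial_ym|\le C\delta^{-1}\omega^{1/4}\le C\delta^{21}$. Altogether the increment of $n^{1/p}m$ is $O_\prec(\delta^{-13}\vartheta)$.

\emph{The process $\cE[f]=\cS[f]-mw$.} By \eqref{gain0}, its drift is $O_\prec(\varrho\delta^{-23}\vartheta)$ in $\norm\cdot_p$. The martingale part of $mw$ is controlled by \eqref{mQV}. For that of $\cS[f]$, the column and the row with entries $\cS[f_+K_\gamma f_-]$ are
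\[
\Theta[f_+]\,(f_-\otimes1)\,H\qquad\text{and}\qquad H^*(f_+\otimes1)\,\Theta[f_-].
\]
Both are $O_\prec(\delta^{-2}\vartheta)$ in $\norm\cdot_p$. By \eqref{BDG}, the increment of $\cE[f]$ is $O_\prec(\delta^{-2}\vartheta)$.
\end{proof}

\subsection{Evolution of the covariance tensor}

Let $\delta\eta\le|y_i|\le1$ for $i=1,\dots,4$. Write
\[
f^i=f(s,y_i),\qquad\cM_{ij}[Y]=f^iYf^j,\qquad T_j=|\cD_j|^{1/2},\qquad\psi_*=\psi_0(\psi_0+1).
\]
The point of the next lemma is that the leading terms on the right-hand sides contain no negative power of $\delta$.

\begin{lemma}\label{lem:tensor}
Simultaneously for all $s\in[0,2]$ and all such $y_i$,
\begin{align}
\norm{T_j(f^1\otimes1)T_j}_p&\prec\psi_2+Z\mu\qquad(j=2,3),\label{ta}\\
\norm{T_1[f^1-f^2]}_2&\prec\bigl(\delta^5+|y_1-y_2|/\eta\bigr)\sqrt{n\psi_1}+\delta^{-2}\sqrt{\psi_*},\label{tb}\\
\norm{T_1\cM_{12}T_1}_p&\prec\psi_1+Z\mu+Z\psi_*/n,\label{tc}\\
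|\langle\cD,(\cM_{12}\otimes\cM_{34})\cD\rangle|&\prec\psi_0^2+\delta^{-6}(\psi_1^2+\psi_2^2).\label{td}
\end{align}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{ta}.} We suppress the factors $\otimes1$. The initial value is $O_\prec(\psi_2)$ by \eqref{Wbounds}, and the drift is $O_\prec(\delta^{-2}\omega^{1/2}\psi_2)$ by Lemma~\ref{lem:one}. Up to a constant, the column square function is
\[
T_j\,f_-^*\,(\cS\otimes\id)\bigl[f_+^*|\cD_j|f_+\bigr]\,f_-\,T_j .
\]
By H\"older's inequality, \eqref{gain} with $r=p$, and \eqref{thin}, its norm $\norm\cdot_{p/2}$ is
\[
O_\prec\bigl(\delta^{-4}\psi_2(\varrho\psi_2+N^{3/p}\mu)\bigr)=O_\prec\bigl((\psi_2+Z\mu)^2\bigr).
\]
The row square function is bounded in the same way, and \eqref{BDG} gives \eqref{ta}.

\emph{Proof of \eqref{tb}.} Put $g=f^1-f^2$ and $v=|y_1-y_2|/\eta$. For $|y|\ge\eta$ we have $\eta\norm{\partial_yf_y}_2\le C\norm w_2\prec\sqrt n$. So at time $0$, if $y_1$ and $y_2$ have the same sign, then $\norm g_2\prec v\sqrt n$. If they have opposite signs, the same bound holds for $g-2\operatorname{sgn}(y_1)\re f_\eta$. The centring \eqref{Kdef} makes every $K_\alpha$ and $\hat K_\alpha$ orthogonal to $\re f_\eta$, so $T_1[\re f_\eta]=0$. In both cases the initial value of $T_1[g]$ has norm $O_\prec(v\sqrt{n\psi_1})$.

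By \eqref{res}, at all times
\begin{equation}\label{div}
f^1_+wf^2_-=\frac{-2\eta\,g}{1-\ee^{y_2(s)-y_1(s)}} .
\end{equation}
Hence $\norm g_2\prec\delta^{-2}(1+v)\sqrt n$. The drift of $-4g$ is
\[
g\Delta^1f^1_-+f^2_+(\Delta^1-\Delta^2)f^1_-+f^2_+\Delta^2g,
\]
and $\Delta^1-\Delta^2$ is $\cE[g]$ plus a scalar $O_\prec(\omega^{1/2})$ times $w$. Its Hilbert--Schmidt norm is therefore $O_\prec(\delta^{-4}\omega^{1/2}(1+v)\sqrt n)$, and $\delta^{-4}\omega^{1/2}\le\delta^5$. Finally, the martingale part of each $T_1[f^i]$ is controlled by
\[
\sum_\alpha\norm{T_1[f_+K_\alpha f_-]}_2^2\le\norm{f_+}^2\norm{f_-}^2\,\norm{\cD_1}_2\,\norm\cC_2\prec\delta^{-4}\psi_* .
\]
This proves \eqref{tb}.

\emph{Proof of \eqref{tc}.} We first claim that
\begin{equation}\label{divbd}
\norm{T_1[f^1_+wf^2_-]}_2\prec\sqrt{n\psi_1}+\delta^{-7}\sqrt{\psi_*}.
\end{equation}
If $|y_1-y_2|\ge\delta^5\eta$, this follows from \eqref{tb}, \eqref{div} and $|y_1(s)-y_2(s)|\ge|y_1-y_2|$. Otherwise $y_1$ and $y_2$ have the same sign, and we move $y_2$ to distance $\delta^5\eta$ from $y_1$. Since $\eta\,\partial_yf=-f_+wf_-/2$, this changes $f_+^1wf_-^2$ by $O_\prec(\delta^2\sqrt n)$ in $\norm\cdot_2$. So \eqref{divbd} holds in all cases.

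Now apply It\^o's formula to $T_1\cM_{12}T_1$. The initial value and the drift terms containing $\Delta$ are $O_\prec(\psi_1)$. The martingale part coming from $f^1$ is estimated as in \eqref{ta}. The additional factor $f^2$ acts on the other tensor factor, so it can be moved outside $\cS\otimes\id$ and bounded in norm. The martingale part coming from $f^2$ is symmetric, with $\tr_2$ in place of $\tr_1$. Both are $O_\prec(\psi_1+Z\mu)$.

The remaining term is the covariation of $f^1$ and $f^2$, which is the map
\begin{equation}\label{cross}
Y\longmapsto-\frac14f^1_+\,\cE[f^1_-Yf^2_+]\,f^2_--\frac1{4n}\tr(f^2_+wf^1_-Y)\,f^1_+wf^2_- .
\end{equation}
The first part has norm $O_\prec(\delta^{-4}\omega)$. The second has rank one. The adjoint of $f^2_+wf^1_-$ is $f_+^1wf_-^2$ with $y_1,y_2$ replaced by $-y_1,-y_2$. Hence \eqref{divbd} applies on both sides, and the second part contributes $O_\prec(\psi_1+\delta^{-14}\psi_*/n)$. This proves \eqref{tc}.

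\emph{Proof of \eqref{td}.} Each $f^i$ acts on one of the four indices of $\cD$. The initial value is $O_\prec(\psi_0^2)$. The drift terms containing $\Delta$ are $O_\prec(\delta^{-5}\omega^{1/2}\psi_0^2)$. The martingale coefficients are sums of terms $\tr K_\alpha Y$, where $Y$ does not depend on $\alpha$ and is a partial trace of a rank-one operator of norm $O_\prec(\delta^{-5}\psi_0^2)$. By \eqref{weak}, the martingale part is also $O_\prec(\delta^{-5}\omega^{1/2}\psi_0^2)$.

There are six covariations. Those of the pairs $(1,3)$ and $(2,4)$ contain $\sum K_\alpha\otimes K_\alpha$ or its transpose, and are $O_\prec(\delta^{-6}\omega\psi_0^2)$ by \eqref{basic2}. For each of the other four pairs, a map of the form \eqref{cross} acts on the two indices in question. Its first part again gives $O_\prec(\delta^{-6}\omega\psi_0^2)$. Its second part contracts these two indices, in each copy of $\cD$, with a matrix of Hilbert--Schmidt norm $O_\prec(\delta^{-2}\sqrt n)$. For $(1,2)$ and $(3,4)$ such a contraction is an application of $\cD_1$, and for $(1,4)$ and $(2,3)$ it is an application of $\cD_2$. These terms are therefore $O_\prec(\delta^{-6}\psi_1^2)$ and $O_\prec(\delta^{-6}\psi_2^2)$, respectively.
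\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

We first show that $U_2$ is regular at scale $\eta'=\delta\eta$. Primes denote the objects attached to $U_2$ and $\eta'$; in particular $n'=\delta n$. By Lemma~\ref{lem:one}, $m'_y$ satisfies the last bound of \eqref{R1}, so $\tr w'\prec\delta n$. Set
\[
A=w'^{1/2}w^{-1/2},\qquad\cA[Y]=AYA^*,\qquad\Gamma=\re f(2,\eta').
\]
By the definition of $W'$, Lemma~\ref{lem:apriori} and \eqref{Wbounds},
\begin{equation}\label{AA}
A^*A=\frac\delta2\int_{\eta'}^1\bigl(f(2,y)-f(2,-y)\bigr)\frac{\dd y}y,\qquad\norm A\prec1,\qquad0\le\Gamma\le C\delta^{-1}A^*w'A .
\end{equation}
Hence $\norm\Gamma_1\prec n$ and $\norm\Gamma_2\prec\sqrt{n/\delta}$. From \eqref{Kdef} we find $K'_\alpha=\cL[K_\alpha]$ and $\hat K'_\alpha=\cL[\hat K_\alpha]$, where
\[
\cL[Y]=\delta^{-1/2}\cA[Y-c(Y)w]=\delta^{-1/2}\bigl(\cA[Y]-c(Y)w'\bigr),\qquad c(Y)=\frac{\tr(\Gamma Y)}{n\re m'_{\eta'}} .
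\]
By \eqref{basic2} and \eqref{ref}, the vectors $(c(K_\alpha))_\alpha$ and $(c(\hat K_\alpha))_\alpha$ have length $O_\prec(\delta^{-1/2}\sigma)$.

\emph{The bounds \eqref{R1}.} The matrices $\Theta'[f'_y]$ and $\cE'[f'_y]$ are obtained from $\Theta[f(2,y)]$ and $\cE[f(2,y)]$ by replacing $K_\alpha$ with $K_\alpha-c(K_\alpha)w$ and then conjugating by $A$. By Lemma~\ref{lem:centre}, the replacement costs $O_\prec(N^{3/p}\delta^{-2}\omega)$ in $\norm\cdot_p$. Since $\norm A\prec1$, Lemma~\ref{lem:one} gives \eqref{R1} at the new scale.

\emph{The bounds \eqref{R2}.} We have $\cD_1'=\cL\cD_1\cL^*$. By H\"older's inequality,
\[
\norm{\cD_1'}_p\le\norm{\cL T_1}_{2p}^2\prec\delta^{-1}\norm{T_1\cA^*\cA T_1}_p+\delta^{-1}\norm{w'}_2^2\,n^{-2}\norm{T_1[\Gamma]}_2^2 .
\]
Here $\cA^*\cA[Y]=A^*AYA^*A$. We insert \eqref{AA} and use \eqref{tc} for the first term, and \eqref{tb} with $y_1=-y_2=\delta\eta$ for the second. This gives
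\begin{equation}\label{rec1}
\norm{\cD'_1}_p\prec\delta\psi_1+Z\mu+Z\psi_*/n .
\end{equation}

For the other norms, let $Y=(c\otimes\id)\cD=\cD_1[\Gamma]/(n\re m'_{\eta'})$. Then
\begin{equation}\label{Dprime}
\delta\,\cD'=(\cA\otimes\cA)\cD-w'\otimes\cA[Y]-\cA[Y]\otimes w'+c(Y)\,w'\otimes w' .
\end{equation}
The first expression for $Y$ gives $\norm Y\prec\delta^{-1/2}\sigma$, and the second gives $\norm Y_2\prec(\psi_0\wedge\psi_1)/\sqrt{\delta n}$. Thus
\[
\norm Y+|c(Y)|\prec\delta^{-1/2}\mu,\qquad|c(Y)|\prec\psi_1/(\delta n).
\]
So the last three terms of \eqref{Dprime} contribute $O_\prec(Z\mu)$ to $\norm{\cD_2'}_p$ and $\norm{\cD'_3}_p$, and $O_\prec(\psi_1/\delta)$ to $\norm{\cD'}_2$. For $j=2,3$, the contribution of the first term to $\norm{\cD_j'}_p$ is at most
\[
\delta^{-1}\norm A^2\,\norm{T_j(A^*A\otimes1)T_j}_p ,
\]
which we bound by \eqref{AA} and \eqref{ta}. Its contribution to $\norm{\cD'}_2$ is $\delta^{-1}\langle\cD,(\cA^*\cA\otimes\cA^*\cA)\cD\rangle^{1/2}$, which we bound by \eqref{AA} and \eqref{td}. We obtain
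\begin{equation}\label{rec2}
\norm{\cD_2'}_p+\norm{\cD_3'}_p\prec\psi_2+Z\mu,\qquad\norm{\cD'}_2\prec\delta\psi_0+Z(\psi_1+\psi_2).
\end{equation}

It remains to compare \eqref{rec1} and \eqref{rec2} with $\psi_0',\psi_1',\psi_2'$. Recall that $\delta^{-1}\le Z\le\kappa^{-1/40}$ and $Z^2\le\sqrt n$. If $n\ge\kappa^{-2/3}$, then $\mu\le\sigma\le C\kappa^{7/12}$. If $n\le\kappa^{-2/3}$, then $\mu\le\kappa^{2/3}+Z\kappa^{1/2}/\sqrt n$. In both cases $Z\mu\le C\kappa^{1/2}$. Moreover,
\[
Z\psi_*/n\le CZ\bigl(n\kappa^2+\kappa+Z\kappa^{1/2}/n\bigr)\le C\psi'_1,\qquad
Z(\psi_1+\psi_2)=Z^3n\kappa^2+2Z\kappa^{1/2}\le C\psi_0' .
\]
Since $\delta\psi_j\le\psi_j'$ for $j=0,1$, this proves \eqref{R2} at the new scale.

\emph{Return to the original law.} Let $\tilde V$ solve \eqref{flow} with $B_\alpha$ in place of $B_\alpha^\circ$. It is independent of $U$ and takes values in the closed group generated by the $\ee^{\ii tB_\alpha}$. Hence $\tilde V_2U$ has the law of $U$. Moreover,
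\[
U_2=\ee^{-\ii\sqrt\eta\,b(U)\cdot\xi(2)}\,\tilde V_2U .
\]
We apply what we have proved to $\ee^{\ii\theta}U$, which also has the law of $U$. It shows that $\ee^{\ii\chi(\theta)}\tilde V_2U$ satisfies \eqref{R1}--\eqref{R2} at scale $\eta'$, where
\[
\chi(\theta)=\theta-\sqrt\eta\,b(\ee^{\ii\theta}U)\cdot\xi(2).
\]
By a union bound over a polynomially fine grid and Lipschitz continuity, these bounds hold simultaneously for all $\theta$. The function $\chi(\theta)-\theta$ is continuous and periodic, so $\chi$ has a zero. Therefore $\tilde V_2U$, and hence $U$, is regular at scale $\eta'$. \qed

\section{Proof of Proposition~\ref{prop:loop}}\label{sec:loop}

Throughout this section $\eta=(\omega N)^{-1}$. Thus $n=1/\omega$ and $n^2\psi_0\le C\omega$. Put $y_j=-2\ii\zeta_j/N$, and abbreviate $F_j=F_{y_j}$ and $m_j=m_{y_j}$. Taking complex conjugates if necessary, we assume $\im\zeta_1>0$. Set
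\[
Y=F_1-F_\eta,\qquad\Psi=\prod_{j=2}^km_j .
\]

\subsection{Comparison with Dyson Brownian motion}

Let $\mathsf R$ be the function of $U$ that equals $(N^{-1}+|\theta|)^{-1}$ at the eigenvalue $\ee^{\ii\theta}$, and let $\mathsf X=1+\tau(\mathsf R)$. Then
\begin{equation}\label{Ybounds}
|F_j\pm1|+|Y|\le C\mathsf R\le CnW,\qquad|Y|\le C\eta\,\mathsf RW,\qquad\tau(\mathsf R^2)\le N\mathsf X .
\end{equation}
Divide the circle into $N$ equal arcs. By invariance under phases, the numbers of eigenvalues in the arcs have the same law. For an arc containing $1$, this number is $O(\im\mathsf s(\zeta_1))$. Minkowski's inequality therefore gives
\begin{equation}\label{Xmom}
\E\mathsf X^{k+1}\le C(\log N)^{k+1}\bigl(1+\E|\mathsf s(\zeta_1)|^{k+1}\bigr).
\end{equation}
So it suffices to prove \eqref{loop} with an error $O(\omega^{1/4}\,\E\mathsf X^{k+1})$.

\begin{lemma}\label{lem:compare}
Let $Y'$ be a function of $U$ with $|Y'|\le C\mathsf R^2$. Then
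\begin{align}
\tau(YS^\circ[Y+2F_\eta])&=m_1^2-1+O_\prec(\omega^{1/2}\mathsf X),\label{c1}\\
\sum_\alpha\tau(B_\alpha^\circ Y)\,\tau(B_\alpha^\circ Y')&=N^{-2}\tau(YY')+O_\prec(\omega\mathsf X^2).\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Put $G=W^{-1}Y$ and $G'=W^{-1}Y'$. By \eqref{Ybounds},
\[
\norm G_1\le Cn\mathsf X,\qquad\norm G_2\prec n^{3/2},\qquad\norm{G'}_2\prec n^{5/2}/\eta .
\]
We have $\tau(YS^\circ[Y])=\tr(G\,\cS[G])/n$, and the left-hand side of \eqref{c2} is $\tr(G\,\cC[G'])/(N^2\eta)$. By \eqref{R2}, replacing $B_\alpha$ with $\hat B_\alpha$ changes each of these by $O_\prec(n^2\psi_0)=O_\prec(\omega)$.

For the reference family we compute exactly. With $\rho=P_\eta/\tr P_\eta$,
\begin{gather*}
\hat S^\circ[Y]=\tau(Y)-N^{-1}\bigl(\rho Y+Y\rho-\tr(\rho^2)Y\bigr),\\
\sum_\alpha\tau(\hat B_\alpha^\circ Y)\,\tau(\hat B_\alpha^\circ Y')=N^{-1}\tr\bigl[(Y/N-\tau(Y)\rho)(Y'/N-\tau(Y')\rho)\bigr].
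\end{gather*}
Since $\norm\rho\prec1/n$, these identities and \eqref{Ybounds} give \eqref{c2} and $\tau(YS^\circ[Y])=\tau(Y)^2+O_\prec(\omega\mathsf X)$.

By \eqref{R1}, $\cS[f_\eta]=w+O_\prec(\omega^{1/2})$. Hence
\[
\tau(YS^\circ[F_\eta])=\tr(G\,\cS[f_\eta])/n=\tau(Y)+O_\prec(\omega^{1/2}\mathsf X).
\]
Together with $\tau(Y)=m_1-1+O_\prec(\omega^{1/2})$, this proves \eqref{c1}.
\end{proof}

\subsection{Integration by parts}

Let $\partial_\alpha$ and $\partial_0$ be the derivatives at $t=0$ along $U\mapsto\ee^{\ii tB_\alpha}U$ and $U\mapsto\ee^{\ii t}U$, and set $D_\alpha=\partial_\alpha-b_\alpha\partial_0$. By invariance, $\E[D_\alpha h]=\E[(\partial_0b_\alpha)h]$ for every smooth function $h$ on $\mathrm U(N)$. We take $h=v_\alpha\Psi$, where $v_\alpha=\tau(B_\alpha^\circ Y)$, and sum over $\alpha$:
\begin{equation}\label{ibp}
\E\sum_\alpha\Bigl[\tau(B_\alpha^\circ D_\alpha Y)\,\Psi+v_\alpha D_\alpha\Psi\Bigr]
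=\E\sum_\alpha\Bigl[(D_\alpha b_\alpha)\,\tau(Y)+(\partial_0b_\alpha)\,v_\alpha\Bigr]\Psi .
\end{equation}
We have $D_\alpha F_y=\frac\ii2(F_y+1)B_\alpha^\circ(F_y-1)$. The bilinear form $\tau(XS^\circ[X'])$ is symmetric, so for all $y,y'$,
\begin{equation}\label{second}
\sum_\alpha\tau\bigl(B_\alpha^\circ D_\alpha(F_y-F_{y'})\bigr)=\frac\ii2\,\tau\bigl((F_y-F_{y'})\,S^\circ[F_y+F_{y'}]\bigr).
\end{equation}

We first bound the right-hand side of \eqref{ibp}. Apply \eqref{second} to $2P_\eta=F_\eta-F_{-\eta}$. This gives
\[
\sum_\alpha D_\alpha b_\alpha=\sum_\alpha\frac{\tau(B_\alpha^\circ D_\alpha P_\eta)}{\tau(P_\eta)}
=\frac{\ii\tr\bigl(\re f_\eta\;\cS[f_\eta-f_\eta^*]\bigr)}{2n\,\tau(P_\eta)}=O_\prec(\omega^{1/2}),
\]
where we used $\cS[f_\eta]=w+O_\prec(\omega^{1/2})$ and $\norm{\re f_\eta}_1\prec n$. Next, $\partial_0b_\alpha=\tau(B_\alpha^\circ\partial_0P_\eta)/\tau(P_\eta)$ and $|\partial_0P_\eta|\le CW^2\le C\eta^{-2}$. So \eqref{c2} gives $\sum_\alpha(\partial_0b_\alpha)v_\alpha=O_\prec(\omega\mathsf X^2)$. The integrand on the right of \eqref{ibp} is therefore $O_\prec(\omega^{1/2}\mathsf X^{k+1})$.

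On the left, \eqref{second} and \eqref{c1} give
\[
\sum_\alpha\tau(B_\alpha^\circ D_\alpha Y)=\frac\ii2(m_1^2-1)+O_\prec(\omega^{1/2}\mathsf X).
\]
Also $D_\alpha m_j=\frac\ii2\tau(B_\alpha^\circ(F_j^2-1))$, and $N^{-2}|\tau(F_\eta(F_j^2-1))|\le C\omega\mathsf X$. Hence \eqref{c2} gives
\[
\sum_\alpha v_\alpha D_\alpha m_j=\frac\ii{2N^2}\,\tau\bigl(F_1(F_j^2-1)\bigr)+O_\prec(\omega\mathsf X^2).
\]
To evaluate this, use $F_j^2-1=-2\partial_{y_j}F_j$ and $\tau(F_1F_j)=1-\coth\bigl(\frac{y_1-y_j}2\bigr)(m_1-m_j)$. Since $\coth(x/2)-2/x$ is analytic and vanishes at $0$,
\[
N^{-2}\tau\bigl(F_1(F_j^2-1)\bigr)=-\partial_{\zeta_j}\frac{m_1-m_j}{\zeta_1-\zeta_j}+O(N^{-2}\mathsf X).
\]
Inserting these estimates into \eqref{ibp}, we obtain
\[
\E\biggl[(m_1^2-1)\prod_{j=2}^km_j-\sum_{j=2}^k\partial_{\zeta_j}\frac{m_1-m_j}{\zeta_1-\zeta_j}\prod_{l\ne1,j}m_l\biggr]=O\bigl(\omega^{1/4}\,\E\mathsf X^{k+1}\bigr).
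\]
With $m_j=-\ii\,\mathsf s(\zeta_j)$ and \eqref{Xmom}, this is \eqref{loop}. \qed

\end{document}
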